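\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Av}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Lie}{\mathcal L}

\begin{document}
\title[Maximizers of the second Laplacian eigenvalue]{Maximizers of the second Laplacian eigenvalue in a conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the second nonzero eigenvalue of the Laplacian attains its maximum, at fixed volume, in every conformal class of dimension $m\geq9$ that is not locally conformally flat. In such a class, attaching a round sphere is never optimal for any eigenvalue. The dimension is sharp: both statements fail for suitable conformal classes on $S^m$ whenever $3\leq m\leq8$. For real projective space, Kim conjectured that the second eigenvalue is largest when a round sphere splits off. We prove this conjecture in dimensions $3$ and $4$ and disprove it in all dimensions $m\geq20$.
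\end{abstract}

\maketitle

\section{\bf Introduction and results}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $m\geq3$, with Laplacian eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. We study the conformal invariants
\[
L_k(M)=L_k(M,[g])=\sup_{g'\in[g]}\lambda_k(M,g')^{m/2}\Vol(M,g').
\]
Spheres and projective spaces carry the class of the round metric $g_0$ unless another class is named. Let $\sigma_m$ be the volume of the unit $m$-sphere, and put $s_m=m^{m/2}\sigma_m$. El Soufi and Ilias \cite{EI86} and Kim \cite{K22} proved, respectively, that
\begin{equation}\label{sphere}
L_1(S^m)=s_m,\qquad L_2(S^m)=2s_m.
\end{equation}
No metric attains the second value, which corresponds to two disjoint round spheres. A round sphere can be attached to any manifold within its conformal class, and in this way Colbois and El Soufi \cite{CE03} obtained
\begin{equation}\label{gap}
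L_{k+1}(M)\geq L_k(M)+s_m,\qquad k\geq0.
\end{equation}

The basic question is whether the sphere is typical. Is the second eigenvalue maximized by splitting off a round sphere, or by a metric on $M$? As usual in this subject, we say that $L_k$ is \emph{attained} if it is realized by a metric $\rho g$ with $\rho\geq0$ continuous. The eigenvalues of such a metric are defined by the min-max principle.

\subsection{\bf Dimensions nine and higher}
Our main result shows that in high dimensions, a single point of nonzero Weyl curvature prevents round spheres from splitting off.

\begin{theorem}\label{high}
If $m\geq9$ and $(M,g)$ is not locally conformally flat, then
\begin{equation}\label{strict}
L_{k+1}(M)>L_k(M)+s_m\qquad\text{for every }k\geq0.
\end{equation}
Moreover, $L_2(M)$ is attained by a metric $|du|_g^2\,g$, where $u:M\to S^n$ is an $m$-harmonic map of class $C^{1,\gamma}$.
\end{theorem}

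\subsection{\bf Dimensions three to eight}
The number $9$ cannot be lowered.

\begin{theorem}\label{low}
Let $3\leq m\leq8$. Let $h$ be a smooth symmetric $2$-tensor on $S^m$ that is not of the form $\Lie_Xg_0+fg_0$, and put $g_t=g_0+th$. For all sufficiently small $t>0$, the metric $g_t$ is not locally conformally flat,
\[
L_2(S^m,[g_t])=L_1(S^m,[g_t])+s_m,
\]
and $L_2(S^m,[g_t])$ is not attained.
\end{theorem}

\subsection{\bf Real projective space}
After the sphere, the simplest locally conformally flat manifold is $\RP^m$. Here $L_1(\RP^m)=(2m+2)^{m/2}\sigma_m/2$ is attained by the round metric \cite{EI86}. Kim \cite{K24} conjectured that every conformal metric with the volume of the round one satisfies
\begin{equation}\label{conj}
\lambda_2(\RP^m,g)<\big((2m+2)^{m/2}+2m^{m/2}\big)^{2/m},
\end{equation}
so that $L_2=L_1+s_m$. The same paper proves $L_2\leq2L_1$. For $m=2$ the sharp bound is due to Nadirashvili and Penskoi \cite{NP18}. The answer turns out to depend on the dimension.

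\begin{theorem}\label{proj}
\textup{(a)} If $m=3$ or $4$, then \eqref{conj} holds. Thus $L_2(\RP^m)=L_1(\RP^m)+s_m$, and this value is not attained.

\textup{(b)} If $m\geq20$, then $L_2(\RP^m)>L_1(\RP^m)+s_m$. Thus \eqref{conj} fails for some smooth metrics. Moreover, $L_2(\RP^m)$ is attained.
\end{theorem}

We do not settle \eqref{conj} for $5\leq m\leq19$. Also, \eqref{strict} does not by itself give maximizers for the third and higher eigenvalues, because spheres that are not round could still split off.

\subsection{\bf Related work}
The existence theory in higher dimensions was developed by Petrides \cite{P22} and Vinokurov \cite{V26}. It produces a maximizer provided certain strict inequalities hold; see Theorem \ref{vin} below, on which we rely. For $\lambda_1$ the required inequality is $L_1(M)>s_m$, which Petrides \cite{P15} proved for every conformal class other than the round sphere. This is the case $k=0$ of \eqref{strict}. To our knowledge, no general geometric condition was known to give the inequality required for $\lambda_2$.

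On surfaces, attaching round spheres is optimal for all higher eigenvalues of $S^2$ \cite{N02,KNPP21} and $\RP^2$ \cite{NP18,Ka21}. Pigazzini \cite{Pi26} recently proved the same for $\lambda_2$ on the torus, and Kang \cite{Kang26} for a one-parameter family of its conformal classes.

Theorems \ref{high} and \ref{low} have counterparts for \emph{minimizing} the second eigenvalue of the \emph{conformal} Laplacian. Ammann and Humbert \cite{AH06} used Aubin's test functions \cite{A76} to obtain minimizers in dimensions at least $11$, outside the locally conformally flat case. Premoselli and V\'etois \cite{PV24} proved nonexistence near the round sphere in dimensions $3$ to $10$. We take from \cite{AH06} the idea of weighing a gain from the Weyl tensor against the cost of gluing.

\section{\bf Proof of Theorem 1}

\subsection{\bf Overview of proofs}
A sphere inserted at scale $\varepsilon$, at a point of nonzero Weyl curvature, can be made to contribute $s_m+c\varepsilon^4$. Separating it from the rest of the manifold costs $O(\varepsilon^{m/2})$, which is smaller when $m>8$. This gives Theorem \ref{high}.

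The upper bounds use the folded trial functions of \cite{N02,GNP09,P14,K22}. Folding saves energy of order $\varepsilon^{m/2}$. For Theorem \ref{low} we compose the folds with diffeomorphisms so that curvature costs only $O(t^2\varepsilon^4)$. For Theorem \ref{proj}(a) we reduce the energy of a folded Veronese map to a function of one variable. Theorem \ref{proj}(b) follows from an explicitly solvable example.

\subsection{Pairs of weights}
A \emph{pair} consists of nonnegative, nonzero functions $\alpha\in L^{m/(m-2)}(M)$ and $\mu\in L^1(M)$. Its quadratic form and its \emph{value} are
\[
Q(f)=\int_M\big(\alpha|df|^2-\mu f^2\big)\,dv_g,\qquad
\mathcal V(\alpha,\mu)=\frac{\big(\int\mu\,dv_g\big)^{m/2}}{\big(\int\alpha^{m/(m-2)}\,dv_g\big)^{(m-2)/2}}.
\]
Its \emph{index} is the largest dimension of a space of smooth functions on which $Q$ is negative definite. By mollification, one may equally use functions in $W^{1,m}\cap L^\infty$.

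These notions are conformally invariant, if the pair is replaced by $(\rho^{1-m/2}\alpha,\rho^{-m/2}\mu)$ when $g$ is replaced by $\rho g$. A metric $\rho g$ yields the pair $(\rho^{m/2-1},\lambda_k(\rho g)\rho^{m/2})$, which has index at most $k$ and value $\lambda_k^{m/2}\Vol$.

\begin{theorem}[Vinokurov {\cite[Theorems 1.1 and 1.4]{V26}}]\label{vin}
Let $k\geq1$. Every pair of index at most $k$ has value at most $L_k(M)$. Furthermore,
\begin{equation}\label{super}
L_k(M)\geq\max_{1\leq i\leq k}\big\{L_{k-i}(M)+L_i(S^m)\big\}.
\end{equation}
If \eqref{super} is strict, then there is an $m$-harmonic map $u\in C^{1,\gamma}(M,S^n)$ such that $|du|^2g$ attains $L_k(M)$ and $\lambda_k(|du|^2g)=1$.
\end{theorem}

Multiplying both weights by one positive constant changes neither the index nor the value. We can therefore arrange that $\int\alpha^{m/(m-2)}=\int\mu=\mathcal V$. If two pairs normalized in this way have disjoint supports, then the value of their sum is the sum of their values. The index of the sum is at most the sum of the indices.

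\subsection{Removing a small ball}
The next lemma is local, so the weights may degenerate elsewhere.

\begin{lemma}\label{hole}
Suppose that on a coordinate ball $B_1$ the integrand of $Q$ is $(a^{ij}\partial_if\partial_jf-vf^2)\,dx$, where $K^{-1}\leq(a^{ij})\leq K$, $K^{-1}\leq v\leq K$ and $\|a^{ij}\|_{C^\gamma}\leq K$. There are $C,\delta_0>0$, depending only on $m,K,\gamma$, such that for $\delta<\delta_0$ the pair
\[
\big((1+C\delta^m)\alpha,\ (1-C\delta^m)\mu\big)\mathbf 1_{M\setminus B_\delta}
\]
has index no larger than that of $(\alpha,\mu)$.
\end{lemma}

\begin{proof}
Write $Q_U$ for the part of $Q$ over a set $U$. Let $A=B_r\setminus B_\delta$, with $\delta<r/2$. By scaling, each $\phi\in H^1(A)$ that vanishes on $\partial B_r$ has an extension $\bar\phi\in H^1_0(B_r)$ with $\|\nabla\bar\phi\|_{L^2(B_r)}\leq C_m\|\nabla\phi\|_{L^2(A)}$. By Poincar\'e's inequality we can fix $r=r(m,K)$ so small that $Q_{B_r}$ is coercive on $H^1_0(B_r)$, and $Q_A(\phi)\geq c\|\bar\phi\|_{H^1}^2$ for all such $\phi$.

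Given a smooth function $f$, put $N=\|f\|_{H^1(B_r\setminus B_{r/2})}$. Let $w$ solve $\partial_i(a^{ij}\partial_jw)+vw=0$ in $B_r$, with $w=f$ on $\partial B_r$. By Schauder theory $w$ is Lipschitz, and $\|w\|_{C^1(B_{r/2})}\leq CN$. Set $\phi=f-w$ on $A$. The equation gives
\[
|Q_A(w,\phi)|=|Q_{B_\delta}(w,\bar\phi)|\leq C\delta^{m/2}N\|\bar\phi\|_{H^1}.
\]
Also $|Q_{B_\delta}(w)|\leq C\delta^mN^2$. Hence
\[
Q_A(f)=Q_A(w)+2Q_A(w,\phi)+Q_A(\phi)\geq Q_{B_r}(w)-C\delta^mN^2.
\]
Let $\tilde f$ equal $w$ in $B_r$ and $f$ elsewhere. Since $N^2\leq K\int_A(\alpha|df|^2+\mu f^2)\,dv_g$, the form of the new pair at $f$ is at least $Q(\tilde f)$, for a suitable $C$. The map $f\mapsto\tilde f$ is linear, so the lemma follows.
\end{proof}

\subsection{The gain from the Weyl tensor}
Assume $m\geq9$, and let the Weyl tensor $W$ be nonzero at $p\in M$. After a conformal change, the Ricci tensor vanishes at $p$. In normal coordinates $x$ at $p$, write $(\det g)^{1/m}(g^{ij})=e^{B(x)}$. The matrix $B$ is symmetric and trace-free, and
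\[
B(x)=H(x)+O(|x|^3),\qquad H_{ij}(x)=\tfrac13W_{ikjl}(p)x^kx^l\not\equiv0.
\]
The symmetries of $W$ give
\begin{equation}\label{TT}
H(x)x=0,\qquad\partial_iH_{ij}=0.
\end{equation}

\begin{proposition}\label{bubble}
There is $c>0$ such that, for all small $\varepsilon>0$, some pair supported in $\{|x|\leq\sqrt\varepsilon\}$ has index at most $1$ and value at least $s_m+c\varepsilon^4$.
\end{proposition}

\begin{proof}
Regard $z=x/\varepsilon$ as a stereographic coordinate on $S^m$, so that $g_0=4(1+|z|^2)^{-2}|dz|^2$. Fix a smooth radial cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Define fields of symmetric endomorphisms of $TS^m$ by
\[
B_\varepsilon(z)=\chi(\sqrt\varepsilon z)B(\varepsilon z),\qquad H_\varepsilon(z)=\varepsilon^2\chi(\sqrt\varepsilon z)H(z).
\]
The metric $g_\varepsilon=g_0(e^{-B_\varepsilon}\cdot,\cdot)$ has the round volume form, which is used in all integrals below. It is conformal to $g$ on $\{|z|\leq\varepsilon^{-1/2}\}$. We have $|B_\varepsilon|\leq C\varepsilon$, and $|z|^8$ is integrable on $S^m$. Therefore
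\begin{equation}\label{sizes}
\|e^{B_\varepsilon}-I-H_\varepsilon\|_{L^2}\leq C\varepsilon^3,\qquad
\tau:=\int(\tr e^{B_\varepsilon}-m)\geq\frac14\int|B_\varepsilon|^2\geq c\varepsilon^4.
\end{equation}

Let $\mathcal E$ be the span of the coordinate functions $y_1,\dots,y_{m+1}$ of $S^m$. In the coordinate $z$, each $\nabla y_a$ is a radial vector field plus a radial function times a constant vector. Thus \eqref{TT} gives $\operatorname{div}_{g_0}(H_\varepsilon\nabla y_a)=0$. With \eqref{sizes} we obtain
\begin{equation}\label{cross}
\int\langle e^{B_\varepsilon}\nabla y,\nabla f\rangle-m\int yf=O\big(\varepsilon^3\|y\|_{L^2}\|f\|_{H^1}\big),\qquad y\in\mathcal E,\ f\in H^1.
\end{equation}

Let $P_{ab}=O(\varepsilon^3)$ be the left side of \eqref{cross} for $y=y_a$ and $f=y_b$. Its trace is $\tau$, because $\sum_a\nabla y_a\otimes\nabla y_a=I$. The products $y_ay_b$, $a\leq b$, are linearly independent on $S^m$. Hence their span contains a function $\psi=O(\varepsilon^3)$ with $\int\psi y_ay_b=P_{ab}$ for all $a,b$. Taking the trace gives $\int\psi=\tau$. On $(S^m,g_\varepsilon)$ consider the pair
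\[
\alpha=1,\qquad\mu=m+\psi-\frac{\tau}{2\sigma_m}.
\]
Let $y\in\mathcal E$, and let $f$ be orthogonal to $\mathcal E$ and to the constants. Then
\[
Q(y)=\frac{\tau}{2\sigma_m}\|y\|_{L^2}^2,\qquad Q(f)\geq c\|f\|_{H^1}^2,\qquad|Q(y,f)|\leq C\varepsilon^3\|y\|_{L^2}\|f\|_{H^1}.
\]
The middle estimate holds because the next eigenvalue of the round sphere is $2m+2$. Since $\tau\geq c\varepsilon^4\gg\varepsilon^6$, we get $Q(y+f)\geq0$. So the pair has index at most $1$. Its value is
\[
s_m\Big(1+\frac{\tau}{2m\sigma_m}\Big)^{m/2}\geq s_m+c\varepsilon^4.
\]

Finally, use the chart $w=z/|z|^2$ at the pole. There $B_\varepsilon$ vanishes for $|w|\leq\sqrt\varepsilon/2$, and elsewhere its gradient is $O(\varepsilon^2|w|^{-3})=O(\sqrt\varepsilon)$. Lemma \ref{hole} therefore applies with constants independent of $\varepsilon$. It removes $\{|w|<\sqrt\varepsilon\}$ and changes the value by $O(\varepsilon^{m/2})=o(\varepsilon^4)$. The remaining pair is transplanted conformally to $\{|x|\leq\sqrt\varepsilon\}\subset M$.
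\end{proof}

\subsection{Attaching the sphere}
Fix $k\geq0$. Let $j\in\{0,\dots,k\}$ be the smallest integer such that
\[
L_k(M)=L_j(M)+L_{k-j}(S^m).
\]
We claim that $L_{j+1}(M)>L_j(M)+s_m$. For $j=0$ this follows from Proposition \ref{bubble} and Theorem \ref{vin}.

Suppose $j\geq1$. Then \eqref{super} is strict for $L_j(M)$. Indeed, if $L_j(M)=L_i(M)+L_{j-i}(S^m)$ with $i<j$, then \eqref{super} on $S^m$ and on $M$ would give $L_k(M)=L_i(M)+L_{k-i}(S^m)$, contrary to minimality. Theorem \ref{vin} thus provides $u\in C^{1,\gamma}$ such that the pair $(|du|^{m-2},|du|^m)$ has index at most $j$ and value $L_j(M)$.

If there is a point $p$ at which $W$ and $du$ are both nonzero, use Lemma \ref{hole} to remove the ball of radius $2\sqrt\varepsilon$ about $p$. This changes the value by $O(\varepsilon^{m/2})$. Otherwise the pair vanishes on the open set $\{W\neq0\}$, and we take any $p$ in that set. In both cases we add the pair from Proposition \ref{bubble} and find
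\[
L_{j+1}(M)\geq L_j(M)+s_m+c\varepsilon^4-C\varepsilon^{m/2}.
\]
The claim follows because $m>8$. By \eqref{super},
\[
L_{k+1}(M)\geq L_{j+1}(M)+L_{k-j}(S^m)>L_k(M)+s_m,
\]
which is \eqref{strict}. In particular $L_2(M)>L_1(M)+s_m>2s_m$. By Kim's theorem \eqref{sphere}, inequality \eqref{super} is then strict for $k=2$. Theorem \ref{vin} gives the maximizer. \qed

\section{\bf Proof of Theorem 2}

\subsection{M\"obius transformations and folding}
For a map $\Phi:M\to S^n$ write $E_g(\Phi)=\int|d\Phi|_g^m\,dv_g$. Let $\B$ be the open unit ball in $\R^{n+1}$, and put
\[
T_p(y)=p+\frac{(1-|p|^2)(y+p)}{|y+p|^2},\qquad J_a(y)=\frac{1-|a|^2}{|y-a|^2},\qquad y\in S^n,\quad p,a\in\B.
\]
For $|p|=1$ set $T_p\equiv p$. Every conformal diffeomorphism of $S^n$ is some $T_{-a}$ followed by an isometry, and it stretches lengths by the factor $J_a$.

For $0<|q|\leq1$, let the fold $F_q$ be the identity on the cap $\{y\cdot q/|q|\leq1-|q|\}$. Off the cap, let it be the conformal reflection in the cap's boundary. Set $F_0=\id$ and $U_{p,q}=T_p\circ F_q$. If $|p|<1$ and $q\neq0$, the two branches of $U_{p,q}$ have stretching factors $J_a$ and $J_b$, where $a,b\in\B$ depend continuously on $(p,q)$.

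When parameters converge in $\overline\B\times\overline\B$, the maps $U_{p,q}$ converge, along a subsequence, outside a finite set. With $R_q$ the reflection in $q^\perp$, the family $\Phi_{p,q}=U_{p,q}$ satisfies
\begin{equation}\label{sym}
\Phi_{p,q}\equiv p\quad\text{if }|p|=1,\qquad\Phi_{R_qp,-q}=R_q\circ\Phi_{p,q}\quad\text{if }|q|=1.
\end{equation}
The change of parameters in the second relation interchanges $a$ and $b$.

\subsection{Orthogonality of trial functions}
Fix a pair of index at most $2$. Choose a smooth $f_1$ with $\int\mu f_1=0$ such that $1$ and $f_1$ span a maximal negative subspace for $Q$. If the index is $1$, take $f_1=0$. Call $\Phi\in W^{1,m}(M,S^n)$ \emph{admissible} if its components satisfy $\int\mu\Phi_i=0$ and $Q(f_1,\Phi_i)=0$. These conditions pass to weak limits in $W^{1,m}$. By maximality they imply $Q(\Phi_i)\geq0$. Summing over $i$ and then applying H\"older's inequality, as in \cite{EI86,K22}, gives
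\begin{equation}\label{ray}
\mathcal V(\alpha,\mu)\leq E_g(\Phi)\qquad\text{for every admissible }\Phi.
\end{equation}

\begin{lemma}\label{degree}
Let $\Phi_{p,q}:M\to S^n$, $(p,q)\in\overline\B\times\overline\B$, be a family that is bounded in $W^{1,m}$, is continuous in $L^1$, and satisfies \eqref{sym}. Then $\Phi_{p,q}$ is admissible for some $(p,q)$ with $|p|<1$.
\end{lemma}

\begin{proof}
We use the degree lemma of Karpukhin and Stern \cite[Lemma 4.2]{KS24}, in the form found in the proof of \cite[Lemma 2.2]{Kang26}. It says that a continuous map $V:\overline\B\times\overline\B\to\R^{n+1}\times\R^{n+1}$ has a zero if $V(p,q)=(p,0)$ for $|p|=1$ and $V(R_qp,-q)=(R_q\oplus R_q)V(p,q)$ for $|q|=1$. Our family is weakly continuous in $W^{1,m}$, so this applies to
\[
V(p,q)=\Big(\int\mu\Phi_{p,q}\Big/\int\mu,\ Q(f_1,\Phi_{p,q})\Big).\qedhere
\]
\end{proof}

\subsection{Distortion}
For the rest of this section $M=S^m$ and $n=m$. Let $\nu_a=\sigma_m^{-1}J_a^m\,dv_{g_0}$. These probability measures depend weakly continuously on $a\in\overline\B$, if $\nu_a$ is taken to be the point mass at $a$ when $|a|=1$. Define the distortion of a metric $g'$ by
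\[
D(g')=\Big(\frac{\tr_{g'}g_0}{m}\Big)^{m/2}\frac{dv_{g'}}{dv_{g_0}}-1\geq0.
\]
Then $D(g_0+\kappa)=\frac14|\kappa^\circ|^2+O(|\kappa|^3)$, where $\kappa^\circ$ is the trace-free part of $\kappa$. For a $C^1$ diffeomorphism $\Xi$ of $S^m$, a change of variables gives
\begin{align}
E_{g_t}(T_{-a}\circ\Xi^{-1})&=s_m\Big(1+\int D(\Xi^*g_t)\,d\nu_a\Big),\label{one}\\
E_{g_t}(U_{p,q}\circ\Xi^{-1})&\leq s_m\Big(2-I(a,b)+\int D(\Xi^*g_t)\,d(\nu_a+\nu_b)\Big).\label{two}
\end{align}
Here $I(a,b)=\sigma_m^{-1}\int\min(J_a,J_b)^m\,dv_{g_0}>0$ is the saving due to the fold.

For a tangent vector field $X$ put
\[
\Theta_X(x)=\frac{x+X(x)}{|x+X(x)|},\qquad e(X)=\tfrac14\big|(h+\Lie_Xg_0)^\circ\big|^2.
\]
The function $e(X)$ is pointwise convex in $X$. Uniformly for $X$ in bounded subsets of $C^1$,
\begin{equation}\label{expand}
D(\Theta_{tX}^*g_t)=t^2\big(e(X)+O(t)\big).
\end{equation}
Let $G(a)=\inf_X\int e(X)\,d\nu_a$. The operator $X\mapsto(\Lie_Xg_0)^\circ$ has injective symbol, so for $a\in\B$ the infimum is attained by a smooth field. By the hypothesis on $h$, the number $\eta=G(0)/4$ is positive.

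\begin{lemma}\label{far}
There are $\rho<1$ and fields $X^{\rm far}_{a,b}=X^{\rm far}_{b,a}$, defined for $\rho\leq|a|,|b|\leq1$ and continuous in $C^1$, such that $\int e(X^{\rm far}_{a,b})\,d(\nu_a+\nu_b)<\eta$. In particular, $G(a)<\eta$ for $|a|\geq\rho$.
\end{lemma}

\begin{proof}
Given $a,b\in S^m$, prescribe the first derivatives of a smooth field $X$ so that $e(X)$ vanishes at $a$ and $b$. This field satisfies the inequality on a neighborhood of $(a,b)$ in $\overline\B\times\overline\B$. Finitely many such neighborhoods cover $S^m\times S^m$. Combine the corresponding fields by a partition of unity, and symmetrize in $a,b$. Convexity preserves the inequality.
\end{proof}

\subsection{Trial maps for the first eigenvalue}
Fix $\rho_1\in(\rho,1)$. From now on $t$ is small, and constants do not depend on it.

\begin{lemma}\label{LS}
For $|a|\leq\rho_1$ there are diffeomorphisms $\Xi_{t,a}=\id+O(t)$ in $C^5$, depending continuously on $a$, such that
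\[
G_t(a):=\int D(\Xi_{t,a}^*g_t)\,d\nu_a=t^2\big(G(a)+O(t)\big).
\]
The number $\gamma_t=\max_{|a|\leq\rho_1}G_t(a)$ satisfies
\[
\gamma_t\geq3\eta t^2,\qquad L_1(S^m,[g_t])\geq s_m(1+\gamma_t).
\]
\end{lemma}

\begin{proof}
We use a Lyapunov--Schmidt reduction. By \eqref{one}, the functional $E_{g_t}(T_{-a}\circ\Theta_Y)$ has the second order Taylor expansion
\[
s_m+\frac{s_m}4\int\big|(th-\Lie_Yg_0)^\circ\big|^2\,d\nu_a
\]
at $(t,Y)=(0,0)$. Its linearized Euler--Lagrange operator in $Y$ is therefore self-adjoint and elliptic. The kernel is the space $\mathcal K$ of conformal Killing fields. The implicit function theorem in $C^{6,\gamma}$ gives a critical point $Y_{t,a}$ of the functional restricted to the $L^2$-orthogonal complement $\mathcal K^\perp$. It depends smoothly on $(t,a)$, and $Y_{t,a}=-tX_a+O(t^2)$, where $X_a$ attains $G(a)$. Set $\Xi_{t,a}=\Theta_{Y_{t,a}}^{-1}$. The expansion of $G_t$ follows, and so does the bound $\gamma_t\geq3\eta t^2$.

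By Lemma \ref{far}, $G_t$ has its maximum at an interior point $a$. Let $u=T_{-a}\circ\Theta_{Y_{t,a}}$. The energy is stationary at $u$ under variations of $Y$ in $\mathcal K^\perp$, under variations of $a$, and under rotations of the target. At $t=0$ the last two kinds of variation span $\mathcal K$. So for small $t$ the three kinds together span all variations, and $u$ is $m$-harmonic.

The $m+1$ components of $u$ are thus independent eigenfunctions of $\tilde g=|du|^2g_t$, with eigenvalue $1$. The metric $\tilde g$ is close to $mT_{-a}^*g_0$, for which $\lambda_1=\dots=\lambda_{m+1}=1<\lambda_{m+2}$. Hence $\lambda_1(\tilde g)=1$. Finally, $\Vol(\tilde g)=E_{g_t}(u)=s_m(1+\gamma_t)$.
\end{proof}

In particular $L_1(S^m,[g_t])>s_m$. A closed, simply connected, locally conformally flat manifold is conformal to the round sphere \cite{Ku49}. So $g_t$ is not locally conformally flat.

\subsection{Trial maps for the second eigenvalue}
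We now reduce the distortion at the place where a conformal factor concentrates. Kang \cite{Kang26} uses a reparametrization of the torus for a similar purpose.

\begin{proposition}\label{family}
There are fields $X_{a,b}=X_{b,a}$, $a,b\in\B$, continuous in $C^1$ and bounded in $C^1$ independently of $t$, such that
\begin{equation}\label{goal}
\int D(\Theta_{tX_{a,b}}^*g_t)\,d(\nu_a+\nu_b)<\gamma_t+I(a,b).
\end{equation}
\end{proposition}

\begin{proof}
First suppose $|a|\leq\rho_1<|b|$. Put $\varepsilon=1-|b|$ and $g'=\Xi_{t,a}^*g_t$, and use $g_0$-normal coordinates $x$ at $b/|b|$. Let $N(x)=\exp^{g'}_{b/|b|}(Ax)$, where $A$ is the positive symmetric isometry from $g_0$ to $g'$ at that point. Then $N(0)=0$ and $N=\id+O(t)$ in $C^3$. Both $N^*g'$ and $g_0$ are in normal form, so
\[
N^*g'-g_0=O(t|x|^2).
\]
With the cutoff $\chi$ used earlier, the map
\[
N_\varepsilon(x)=x+\chi(x/\sqrt\varepsilon)\big(N(x)-x\big)
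\]
extends by the identity to $S^m$. It equals $\id+O(t)$ in $C^1$, uniformly in $\varepsilon$. Define $X^{\rm mix}_{a,b}=X^{\rm mix}_{b,a}$ by $\Theta_{tX^{\rm mix}_{a,b}}=\Xi_{t,a}\circ N_\varepsilon$. These fields are continuous and uniformly bounded in $C^1$.

The distortion $D^{\rm mix}=D(N_\varepsilon^*g')$ is at most $Ct^2$ everywhere. It equals $D(g')$ for $|x|\geq2\sqrt\varepsilon$. For $|x|\leq\sqrt\varepsilon$,
\[
D^{\rm mix}\leq Ct^2|x|^4\leq Ct^2|x|^{m/2}.
\]
This is the only place where $m\leq8$ is used. The density of $\nu_a$ is comparable to $1$, and that of $\nu_b$ is comparable to $\varepsilon^m(\varepsilon^2+|x|^2)^{-m}$. Thus $\nu_a(|x|\leq2\sqrt\varepsilon)$, $\nu_b(|x|>\sqrt\varepsilon)$ and $\int|x|^{m/2}\,d\nu_b$ are all $O(\varepsilon^{m/2})$. Also, both densities are bounded below on $\{|x|\leq\sqrt\varepsilon\}$. Therefore
\begin{equation}\label{mix}
\int D^{\rm mix}\,d(\nu_a+\nu_b)\leq G_t(a)+Ct^2\varepsilon^{m/2},\qquad I(a,b)\geq c\varepsilon^{m/2}.
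\end{equation}
For small $t$ this proves \eqref{goal} for $X^{\rm mix}$. By \eqref{expand}, \eqref{mix} and Lemma \ref{far}, we can also fix $\rho_2\in(\rho_1,1)$ so that
\begin{equation}\label{shell}
\int e(X^{\rm mix}_{a,b})\,d(\nu_a+\nu_b)\leq2\eta\qquad\text{if }\rho\leq|a|\leq\rho_1\text{ and }|b|>\rho_2.
\end{equation}

Fix $\rho_3\in(\rho_2,1)$, and let $r_-\leq r_+$ be the numbers $|a|,|b|$. The open sets
\[
\Omega_1=\{r_-<\rho_1,\ r_+>\rho_2\},\qquad\Omega_2=\{r_->\rho\},\qquad\Omega_3=\{r_+<\rho_3\}
\]
cover $\B\times\B$. Take a subordinate partition of unity $\chi_1,\chi_2,\chi_3$, symmetric in $a,b$, and set $X=\chi_1X^{\rm mix}+\chi_2X^{\rm far}$. We check \eqref{goal} in three cases.

On $\Omega_3$ the left side is $O(t^2)$, while $I\geq c>0$. On $\Omega_2\setminus\Omega_3$, convexity together with Lemma \ref{far} and \eqref{shell} bounds the left side by $t^2(2\eta+O(t))\leq\gamma_t$. At all remaining points, $X=X^{\rm mix}$.
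\end{proof}

\subsection{Rayleigh quotient estimate}
Fix a small $t$ and a pair of index at most $2$ on $(S^m,g_t)$. Choose continuous functions $\zeta_j(|p|,|q|)\in[0,1]$ that vanish near $\{|p|=1\}\cup\{q=0\}$ and equal $1$ when $|p|\leq1-1/j$ and $|q|\geq1/j$. The family
\[
U_{p,q}\circ\Theta_{t\zeta_jX_{a,b}}^{-1}
\]
satisfies the hypotheses of Lemma \ref{degree}, because $X_{a,b}=X_{b,a}$. So it has an admissible member $\Phi_j=U_{p_j,q_j}\circ\Psi_j$. The diffeomorphisms $\Psi_j$ are uniformly bi-Lipschitz. The numbers $|p_j|$ stay away from $1$, since otherwise a subsequence of $\Phi_j$ would tend in measure to a constant unit vector.

If $\zeta_j(|p_j|,|q_j|)=1$ for some $j$, then \eqref{ray}, \eqref{two}, \eqref{goal} and Lemma \ref{LS} give
\[
\mathcal V(\alpha,\mu)<s_m(2+\gamma_t)\leq L_1(S^m,[g_t])+s_m.
\]
Otherwise $q_j\to0$, and so $\Phi_j-T_{p_j}\circ\Psi_j\to0$ in measure. Any weak limit of the maps $T_{p_j}\circ\Psi_j$ is then admissible. By \eqref{one} and lower semicontinuity, its energy is at most $s_m(1+Ct^2)<2s_m$.

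In either case $\mathcal V(\alpha,\mu)<L_1+s_m$. Together with \eqref{gap}, this proves Theorem \ref{low}. \qed

\section{\bf Proof of Theorem 3}

\subsection{The Veronese map}
Let $n=m(m+3)/2$, and identify $\R^n$ with the trace-free symmetric matrices of size $m+1$. The Veronese embedding
\[
\Phi:\RP^m\to S^{n-1},\qquad\Phi(x)=\sqrt{\tfrac{m+1}m}\,\Big(xx^T-\frac I{m+1}\Big),
\]
has $|d\Phi|^2=2m+2$, so its energy is $L_1(\RP^m)$. We write $\Av$ and $\Prob$ for the mean and the normalized volume on the round $\RP^m$.

\begin{lemma}\label{skew}
Let $F\in C^1[-1,1]$ have a convex derivative. Among unit vectors $e\in\R^n$, the mean $\Av F(e\cdot\Phi)$ is largest when $e\in\Phi(\RP^m)$.
\end{lemma}

\begin{proof}
By uniform approximation, we may assume that $F$ is smooth and $F'''>0$. After a rotation, $e\cdot\Phi=Z:=\sum c_ix_i^2$, where $\sum c_i=0$ and $\sum c_i^2=(m+1)/m$. Put $\mathcal F(c)=\Av F(Z)$, so that $\partial_i\mathcal F=\Av[x_i^2F'(Z)]$. Integration by parts along the rotation field $x_i\partial_j-x_j\partial_i$ gives
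\[
\Av\big[(x_i^2-x_j^2)f(Z)w\big]=2(c_i-c_j)\,\Av\big[x_i^2x_j^2f'(Z)w\big]
\]
for any smooth $f$ and any $w$ that depends only on the other coordinates. If $c_1>c_2>c_3$, two applications of this identity yield
\[
\sum_{i=1}^3\frac{\partial_i\mathcal F}{\prod_{j\leq3,\,j\neq i}(c_i-c_j)}=4\,\Av\big[x_1^2x_2^2x_3^2F'''(Z)\big]>0.
\]
The left side is a derivative of $\mathcal F$ along the circle on which $c_1+c_2+c_3$ and $c_1^2+c_2^2+c_3^2$ are fixed. It is taken in the direction of decreasing $c_2-c_3$. Hence, at a maximum of $\mathcal F$, the two smallest of any three coefficients coincide. So all coefficients except the largest are equal, which means $e\in\Phi(\RP^m)$.
\end{proof}

\subsection{Dimensions three and four}
Let $r=s_m/L_1(\RP^m)=2\big(m/(2m+2)\big)^{m/2}$ and $c=1-r$. Writing $a=\tanh(\beta/2)e$ with $|e|=1$ and $\beta\geq0$, we have
\[
J_a\circ\Phi=1/\ell_a,\qquad\ell_a=\cosh\beta-(e\cdot\Phi)\sinh\beta.
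\]
The following one-variable estimate is proved in the appendix.

\begin{lemma}\label{calc}
Let $m=3$ or $4$. There is a function $\varphi\in C^1(0,\infty)$ with concave derivative such that $\varphi(\ell)\geq(\ell^{-m}-c)_+$ and $\varphi(1)=r$, and such that $\Av\varphi(\ell_a)<r$ whenever $\beta>0$ and $e\in\Phi(\RP^m)$.
\end{lemma}

By Lemma \ref{skew}, $\Av\varphi(\ell_a)<r$ for every $a\neq0$. We now use the truncation
\[
\max(A,B)\leq c+(A-c)_++(B-c)_+,
\]
an idea from Pigazzini's work on the torus \cite{Pi26}. It gives
\[
\frac{E_{g_0}(U_{p,q}\circ\Phi)}{L_1(\RP^m)}\leq\Av\max(\ell_a^{-m},\ell_b^{-m})\leq c+\Av\varphi(\ell_a)+\Av\varphi(\ell_b)\leq1+r,
\]
where we take $b=a$ if $q=0$. The last inequality is strict unless $a=b=0$, and in that case the left side is at most $1$. So every map $U_{p,q}\circ\Phi$ has energy less than $L_1+s_m$. By Lemma \ref{degree} and \eqref{ray}, every pair of index at most $2$ has value less than $L_1+s_m$. With \eqref{gap}, this proves part (a).

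\subsection{A pair of index at most two}
Now let $m\geq20$. The complement of a point in $\RP^m$ is conformal to the product cylinder $\R\times S^{m-1}$ modulo $(\tau,\omega)\mapsto(-\tau,-\omega)$. Put $s=\sqrt2\,\tau$ and $q=(m-1)/2$. With respect to the product metric, take
\[
\alpha=\sech^qs,\qquad\mu=\big(m-1+(m+3)\sech^2s\big)\sech^qs.
\]
Expand a smooth function on $\RP^m$ in spherical harmonics of $\omega$. A coefficient $\phi(s)$ of degree $l$ has parity $(-1)^l$, and $\phi,\phi'$ are bounded. Its contribution to $Q$ is a positive multiple of the quadratic form, in $L^2(\alpha\,ds)$, of the operator
\[
2A+l(l+m-2)-2q,\qquad\text{where }A\phi=-\alpha^{-1}(\alpha\phi')'-(q+2)\sech^2s\;\phi.
\]
Direct differentiation shows that $A\phi_*=\kappa\phi_*$ for each of
\[
(\phi_*,\kappa)=(\sech s,\,-q-1),\quad(\tanh s,\,0),\quad\big(((q-2)\sinh^2s-3)\tanh s,\ 2q-4\big).
\]
If $\phi$ vanishes at the zeros of $\phi_*$, then the form of $A-\kappa$ at $\phi$ equals $\int\alpha\phi_*^2\,((\phi/\phi_*)')^2\,ds\geq0$. There are no boundary terms at infinity, since $\alpha$ decays and $\phi_*'/\phi_*$ stays bounded there.

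The first solution shows that all degrees $l\geq2$ contribute nonnegatively, because $2m-4q-2=0$. The second does the same for $l=1$, where $\phi$ is odd. For $l=0$ impose the two conditions $\phi(0)=\phi(s_0)=0$, where $s_0$ is the positive zero of the third solution. The contribution is then nonnegative because $2q-4\geq q$. So the pair has index at most $2$.

\subsection{The value of the pair}
Let $K(a)=\int_\R\sech^as\,ds$ and $q'=qm/(m-2)$. We have $K(q+2)=qK(q)/(q+1)$ and $\sigma_m=\sigma_{m-1}K(m)$. Hence
\[
R:=\frac{\mathcal V(\alpha,\mu)}{L_1(\RP^m)}=\frac1{\sqrt2}\Big(\frac{(m-1)(m+2)}{(m+1)^2}\Big)^{m/2}\frac{K(q)^{m/2}}{K(q')^{(m-2)/2}K(m)}.
\]
Write $K(a)=\sqrt{2\pi/a}\,e^{\theta(a)}$. Then
\[
\theta(a)=\int_0^\infty e^{-a\xi}\,\frac{\tanh(\xi/2)}{2\xi}\,d\xi,
\]
since both sides tend to $0$ at infinity and satisfy $\theta(a)+\theta(a+1)=\frac12\log(1+1/a)$. Put $x=1/m$. Then $\log R=R_1+R_2$, where
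\begin{align*}
R_1&=\frac1{2x}\log\frac{(1-x)(1+2x)}{(1+x)^2}-\frac12\log(1-x)-\frac{1-2x}{4x}\log(1-2x),\\
R_2&=\frac m2\theta(q)-\frac{m-2}2\theta(q')-\theta(m).
\end{align*}
The Taylor series of $R_1$ begins
\[
-\tfrac34x+\tfrac34x^2-\tfrac{49}{24}x^3+\tfrac{21}8x^4,
\]
and its $j$th coefficient is at most $2^j$ in absolute value. For $x\leq1/20$ the remainder is therefore at most $36x^5$ in absolute value.

To estimate $R_2$, note that $\frac14-\frac{\xi^2}{48}\leq\frac{\tanh(\xi/2)}{2\xi}\leq\frac14$ and $me^{-q\xi}-(m-2)e^{-q'\xi}>0$. Integrating gives
\[
R_2\geq\frac34x-\frac43x^3\Big(1+\frac{x^2}{(1-x)^2}\Big)\geq\frac34x-\frac43x^3-\frac32x^5.
\]
Adding the two estimates, we obtain
\[
R-1\geq\log R\geq\frac3{4m^2}-\frac{27}{8m^3}\geq\frac{0.58}{m^2}.
\]
On the other hand, $(1+1/m)^{m/2}\geq3/2$ and $m^22^{-m/2}\leq400/1024$, so
\[
\frac{s_m}{L_1(\RP^m)}\leq\frac43\,2^{-m/2}\leq\frac{0.53}{m^2}.
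\]
By Theorem \ref{vin}, $L_2(\RP^m)\geq\mathcal V(\alpha,\mu)>L_1(\RP^m)+s_m>2s_m$. Thus \eqref{super} is strict for $k=2$, and $L_2(\RP^m)$ is attained. This proves part (b). \qed

\appendix
\section{\bf Proof of Lemma \ref{calc}}
Put $y=e^{-\beta}\in(0,1)$ and $\ell=\ell_a$. For $e=\Phi(x_0)$ and $u=1-(x\cdot x_0)^2$ we have
\[
\ell=y+bu,\qquad b=\frac{(m+1)(1-y^2)}{2my}.
\]
The variable $u\in[0,1]$ has density $\frac2\pi\sqrt{u/(1-u)}$ when $m=3$, and $\frac34u/\sqrt{1-u}$ when $m=4$. The mean of $\ell$ is $\cosh\beta=1+(1-y)^2/(2y)$, and its variance is $(\sinh^2\beta)/n$. We write $\psi(\ell)=\ell^{-m}-\varphi(\ell)$.

\subsection{The function $\varphi$}
For $m=3$ we have $r=0.45927\ldots$. Let $p=(1-4r/3)^{-1}=2.579\ldots$ and $d=pr/3=0.3949\ldots$. Define
\[
\varphi(\ell)=\ell^{-3}-c\quad(\ell\leq1),\qquad\varphi(\ell)=r\Big(1-\frac{\ell-1}d\Big)_+^p\quad(\ell\geq1).
\]
Since $(p-1)/d=4$, the two pieces agree to second order at $1$, and $\varphi''$ is nonincreasing. For $\ell\geq1$ we have $-\varphi'\leq3e^{-4(\ell-1)}\leq3\ell^{-4}$. So $\psi$ is nonincreasing and $\psi\leq c$.

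For $m=4$ we have $r=8/25$. Let $\ell_0=29/25$. Let $\varphi$ be the $C^1$ function that vanishes on $[\ell_0,\infty)$ and has $\varphi''=\max(20\ell^{-6},25)$ on $(0,\ell_0)$. On $(0,\ell_0)$ the function $\psi$ is concave, with maximum $c$ at $\ell=1$. Also
\[
\psi(0+)=c-\tfrac{35}2+\tfrac{75}4\big(\tfrac45\big)^{1/3}>0.58>\ell_0^{-4}.
\]
Concavity therefore gives
\begin{equation}\label{major}
\varphi(\ell)\leq(\ell^{-4}-\ell_0^{-4})_+.
\end{equation}

In both dimensions $\varphi\geq(\ell^{-m}-c)_+$, $\varphi(1)=r$, $\varphi'(1)=-m$, and $\varphi'$ is concave. It remains to prove $\Av\varphi(\ell)<r$.

\subsection{Values of $y$ near $1$}
Let $\ell_*=\cosh\beta+(\sinh\beta)/n$. Take the quadratic polynomial that equals $\varphi$ at $y$ and is tangent to it at $\ell_*$. It lies above $\varphi$ on $[y,\infty)$, because $\varphi'$ is concave. The masses $1/(n+1)$ at $y$ and $n/(n+1)$ at $\ell_*$ have the same mean and variance as $\ell$. Hence
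\[
(n+1)\Av\varphi(\ell)\leq\varphi(y)+n\varphi(\ell_*).
\]
Here $\ell_*=1+\xi$, with $\xi=(1-y)(n+1-(n-1)y)/(2ny)$. Use $\varphi(1+\xi)\leq r-m\xi+\frac12\varphi''(1)\xi^2$. When $m=4$, use also $\varphi(y)\leq y^{-4}-c+\frac52(1-y)^2$. We find that $(n+1)y(1-y)^{-2}(\Av\varphi(\ell)-r)$ is at most
\begin{align*}
&y^{-2}+2y^{-1}+3+\frac{2(5-4y)^2}{3y}-15&&(m=3),\\
&y^{-3}+2y^{-2}+3y^{-1}+4+\frac{5y}2+\frac{25(15-13y)^2}{112y}-30&&(m=4).
\end{align*}
Both expressions decrease on $(0,1]$. The first is below $-1.3$ at $y=2/3$, and the second is below $-0.9$ at $y=0.69$. This settles $y\geq2/3$ for $m=3$ and $y\geq0.69$ for $m=4$.

\subsection{Dimension four, $y\leq0.69$}
Put $w=y/\ell_0<0.6$ and $u_0=(\ell_0-y)/b\leq1$. For $0\leq v\leq1$,
\[
\int_0^v\frac{u(v-u)^2}{\sqrt{1-u}}\,du=\frac{v^4}{12}P(v),
\]
where $P$ is a power series with positive coefficients, $P(0)=1$, $P'(0)=1/5$ and $P(1)=48/35$. Thus $P(v)\leq1+v/5+6v^2/35$. For $v\leq u_0$ the integral is therefore at most $\int_0^vu(1+\kappa u)(v-u)^2\,du$, where $2\kappa=1+6u_0/7$.

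Since $\varphi''$ is nonincreasing, $\varphi(y+bu)$ is a positive superposition of the functions $(v-u)_+^2$ with $v\leq u_0$. Applying the last bound and then \eqref{major}, we get
\begin{align*}
\Av\varphi(\ell)&\leq\frac34\int_0^{u_0}u(1+\kappa u)\big((y+bu)^{-4}-\ell_0^{-4}\big)\,du\\
&=r\,\frac{(1-w)^3(1+3w+2\kappa u_0w)}{(1-y^2)^2}.
\end{align*}
Now $y^2\leq1.35w^2$, and for $w\leq0.6$,
\[
u_0\leq\frac{2.16w(1-w)}{1-1.35w^2}\leq2.16w(1-w/3).
\]
The function $(1-w/3)(1+1.86w(1-w/3))$ increases on $[0,0.6]$ and stays below $1.52$. It follows that $2\kappa u_0\leq3.3w$. Finally,
\[
(1-1.35w^2)^2-(1-w)^3(1+3w+3.3w^2)=w^3(1.9-5.0775w+3.3w^2)>0
\]
on $(0,0.6]$. Hence $\Av\varphi(\ell)<r$.

\subsection{Dimension three, $y\leq2/3$}
For a positive definite $4\times4$ matrix $A$ one has $\Av(x^TAx)^{-2}=(\det A)^{-1/2}$. Differentiating in the direction of the identity matrix gives
\[
\Av\ell^{-3}=F(y^2),\qquad F(z)=r(1+5z)(1+z/2)^{-5/2}.
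\]
The function $F$ is concave on $[0,1]$, since $F'(z)=\frac{15}4r(1-z)(1+z/2)^{-7/2}$. We must show that $\Av\psi(\ell)>F(y^2)-r$.

\smallskip\noindent\emph{The range $1/3\leq y\leq2/3$.}
First we check that $c-\psi(1+\xi)\leq\xi/2$ for $\xi\geq0$.
\begin{itemize}
\item For $\xi\leq0.2$, Taylor's theorem gives $c-\psi(1+\xi)\leq10\xi^3$.
\item For $0.2\leq\xi\leq0.4$, convexity and $\varphi(1.2)\leq0.1$ give $\varphi(1+\xi)\leq(0.4-\xi)/2$. Also $(1+\xi)^{-3}+\xi\geq\frac433^{1/4}-1>c+0.2$.
\item For $\xi\geq0.4$ we have $\varphi(1+\xi)=0$ and $(1+\xi)^{-3}+\xi/2\geq\frac236^{1/4}-\frac12>c$.
\end{itemize}
Next, $v^{-3/2}\Prob(u\leq v)$ increases on $(0,1]$, and $\Prob(\ell\leq1)\leq\Prob(u\leq0.6)<0.26$. Hence $\Av(1-\ell)_+\leq\frac25(1-y)\Prob(\ell\leq1)<0.07$. So it suffices to prove
\[
F(y^2)+\frac{(1-y)^2}{4y}+0.035<1.
\]
The tangent lines at $1/9$ and $4/9$ give
\[
F(z)\leq\min\big\{0.625+1.267(z-\tfrac19),\ 0.897+0.474(z-\tfrac49)\big\},\qquad\tfrac19\leq z\leq\tfrac49.
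\]
Use the first bound for $y\leq1/2$ and the second for $y\geq1/2$. The resulting functions of $y$ are convex. At $y=1/3$, $1/2$ and $2/3$ they are below $0.994$, $0.966$ and $0.974$, respectively.

\smallskip\noindent\emph{The range $0<y\leq1/3$.}
The largest value of $\ell$ is $Y=(2+y^2)/(3y)\geq19/9$, and
\[
\Av\psi(\ell)=Y^{-3}+\int_1^Y\big(-\psi'(s)\big)\Prob(\ell\leq s)\,ds.
\]
The measure $-\psi'\,ds$ on $[1,Y]$ has mass $c-Y^{-3}$, and its barycenter is at least $3/2$. Indeed,
\[
\int_1^Y\big(s-\tfrac32\big)\big(-\psi'(s)\big)\,ds=\frac{1-Y^{-2}}2-\frac{rd}{p+1}-\frac c2-\frac{Y-3/2}{Y^3}
\]
increases for $Y\geq3/2$ and exceeds $0.001$ at $Y=19/9$.

The function $\Prob(\ell\leq s)$ is convex on $[y,Y]$. Since $(3/2-y)/b\geq1.95y$,
\[
\Prob(\ell\leq3/2)\geq\frac4{3\pi}(1.95y)^{3/2}\geq P_0:=1.15y^{3/2}.
\]
Jensen's inequality and the arithmetic-geometric mean inequality now give
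\[
\Av\psi(\ell)\geq(1-P_0)Y^{-3}+cP_0\geq2.2y^3+0.31y^{3/2}+0.31y^{3/2}\geq1.78y^2.
\]
By concavity, $F(y^2)-r\leq\frac{15}4ry^2<1.73y^2$. The lemma is proved. \qed

\end{document}
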